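\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Global solutions without heat conduction]{Global solutions and bounded entropy for the three-dimensional compressible Navier-Stokes equations without heat conduction: with far field vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a viscous ideal gas of finite mass in $\R^3$, with constant viscosities, no heat conduction, and vacuum at the far field. The coefficients are subject to a condition that holds for monatomic gases and for air. We prove that small velocity and pressure give rise to a global solution, without any symmetry assumption. For axisymmetric data, with or without swirl, this solution is strong and unique. If such data are also symmetric about the origin, with bounded entropy and density comparable to $(1+|x|)^{-\ell}$, then the entropy stays bounded on every finite time interval if and only if $\ell\le6/\gamma$. Smallness of the data does not weaken the viscous heating, because the pressure equation is quadratic. The heating is controlled instead by a new Lyapunov functional, the Fisher information of the pressure.
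\end{abstract}

\maketitle

\section{Introduction}

The density $\rho$, velocity $u$, and pressure $p$ of a viscous ideal gas that does not conduct heat satisfy
\begin{align}
\rho_t+\dv(\rho u)&=0,\label{erho}\\
\rho\dot u+\nabla p&=Lu:=\mu\Delta u+(\mu+\lambda)\nabla\dv u,\label{eu}\\
\dot p+\gamma p\dv u&=(\gamma-1)Q,\qquad Q:=2\mu|\mathbb Du|^2+\lambda(\dv u)^2.\label{ep}
\end{align}
Here a dot denotes $\partial_t+u\cdot\nabla$, and $\mathbb Du$ is the symmetric part of $\nabla u$. The constants satisfy $\mu>0$, $2\mu+3\lambda\ge0$, and $\gamma>1$. The entropy is $s=c_v\log\frac{p}{A\rho^\gamma}$, with positive constants $c_v$ and $A$, and its evolution is given by
\begin{equation}\label{es}
(\partial_t+u\cdot\nabla)\frac p{\rho^\gamma}=(\gamma-1)\frac Q{\rho^\gamma}\ge0.
\end{equation}
We study the Cauchy problem in $\R^3$ with data $(\rho_0,u_0,p_0)$ vanishing at infinity. The right-hand side of \eqref{es} is then singular at the far field.

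In the absence of vacuum, global solutions near a constant state were constructed by Matsumura--Nishida \cite{MN} for heat conducting gases, and by Duan--Ma \cite{DM} without heat conduction. In the presence of vacuum, local strong solutions were obtained by Cho--Kim \cite{CK}. They are global for small data in the isentropic case \cite{HLX} and in the heat conducting case \cite{HL,WZ,Li}; see \cite{FSW} for a recent two-dimensional result. In these works the pressure is either a function of the density or is regularized through the diffusion of the temperature.

For \eqref{erho}--\eqref{ep} in several dimensions, the known results on the Cauchy problem with vacuum point towards breakdown. Xin \cite{Xin} and Xin--Yan \cite{XY} proved that classical solutions blow up, however small the data, if the density has compact support or an isolated mass group. Rozanova \cite{Roz} obtained a related result for rapidly decaying solutions. Huang--Xin \cite{HX} gave a blow-up criterion and recorded global existence as an open problem. Global expanding solutions are known for a spherically symmetric free boundary problem with zero bulk viscosity \cite{LY}.

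The behavior of the entropy at a far field vacuum was first analyzed by Li--Xin \cite{LX1}. They constructed global entropy-bounded solutions of \eqref{erho}--\eqref{ep} in one dimension, for densities decaying no faster than $|x|^{-2}$, and left the multi-dimensional case for later study. For heat conducting gases, the same decay condition propagates bounded entropy in one and three dimensions \cite{LX2,LX3}, and it is sharp in one dimension \cite{LX4}. In $\R^3$ this condition excludes finite mass.

Two questions thus arise for a non-conducting gas of finite mass in $\R^3$. \textit{Can its motion be continued for all time, and if so, can its entropy remain bounded?} We know of no published answer to either question. In this paper both are answered affirmatively, under the assumption
\begin{equation}\label{coef}
1<\gamma\le\frac53,\qquad c:=\frac{2\mu(\gamma-1)}{2\mu+\lambda}\ge\frac3{10}.
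\end{equation}
Since $2\mu+\lambda\ge\frac43\mu$, we also have $c\le1$. With zero bulk viscosity, \eqref{coef} means $\frac65\le\gamma\le\frac53$. It allows any bulk viscosity $\lambda+\frac23\mu$ up to $\frac{28}9\mu$ when $\gamma=\frac53$, and up to $\frac43\mu$ when $\gamma=\frac75$. Monatomic gases and air are therefore included.

We write $\|\cdot\|_q$ for the norm of $L^q=L^q(\R^3)$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and
\[
D_0^1=\{u\in L^6:\nabla u\in L^2\},\qquad D^{2,q}=\{u\in L^1_{loc}:\nabla^2u\in L^q\}.
\]
Cylindrical coordinates are denoted by $(r,\theta,z)$. Axisymmetric means equivariant under rotations about the $z$-axis, so swirl is allowed.

\begin{definition}
A triple $(\rho,u,p)$ is a strong solution on $[0,T]$ if it takes the initial data, satisfies \eqref{erho}--\eqref{ep} a.e., and
\begin{gather*}
(\rho,p)\in C([0,T];L^1\cap H^1\cap W^{1,6}),\qquad u\in C([0,T];D_0^1\cap D^{2,2})\cap L^2(0,T;D^{2,6}),\\
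u_t\in L^2(0,T;D_0^1),\qquad\sqrt\rho\,u_t\in L^\infty(0,T;L^2).
\end{gather*}
It is global if this holds for every finite $T$.
\end{definition}

The data will satisfy, for some $h\in L^2$,
\begin{equation}\tag{H1}
\begin{gathered}
\rho_0>0,\quad p_0>0,\quad(\rho_0,p_0)\in L^1\cap H^1\cap W^{1,6},\\
u_0\in D_0^1\cap D^{2,2},\qquad Lu_0-\nabla p_0=\sqrt{\rho_0}\,h.
\end{gathered}
\end{equation}

\begin{theorem}[\textbf{Global existence}]\label{T1}
Assume \eqref{coef}, and let $M\ge1$. There is $\eps_0=\eps_0(M,\mu,\lambda,\gamma)>0$ with the following property. Suppose that {\rm(H1)} holds and that, for some $\eps\in(0,\eps_0]$,
\begin{equation}\tag{H2}
\begin{gathered}
\|p_0\|_1+\|\nabla\sqrt{p_0}\|_2+\|\rho_0^\gamma/p_0\|_\infty\le M,\\
\|\rho_0\|_{3/2}+\|\rho_0\|_\infty\le\eps,\qquad\eps\|h\|_2^2\le M.
\end{gathered}
\end{equation}
Then the Cauchy problem has a solution on $\R^3\times(0,\infty)$ such that
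\begin{gather*}
\rho\in L^\infty(0,\infty;L^1\cap L^\infty),\quad p\in L^\infty(0,\infty;L^1\cap L^3),\quad u\in L^\infty(0,\infty;D_0^1),\\
(\nabla\sqrt p,\sqrt\rho\,\dot u)\in L^\infty(0,\infty;L^2),\qquad(\nabla p,\dot p,\nabla^2u,\nabla\dot u)\in L^2(0,\infty;L^2).
\end{gather*}
Equation \eqref{erho} and the initial conditions hold in the sense of distributions, and \eqref{eu}--\eqref{ep} hold a.e. The energy $\int(\frac12\rho|u|^2+\frac p{\gamma-1})dx$ is conserved, and
\begin{equation}\label{rhob}
\rho^\gamma\le Cp,\qquad0\le\rho\le C(\eps^{-\gamma}+t)^{-1/\gamma},
\end{equation}
with $C=C(M,\mu,\lambda,\gamma)$. This solution coincides with the local strong solution as long as the latter exists.
\end{theorem}

\begin{theorem}[\textbf{Global well-posedness}]\label{T2}
In Theorem \ref{T1}, assume in addition that
\begin{equation}\tag{H3}
(\rho_0,u_0,p_0)\mbox{ is axisymmetric},\qquad r^{-1/2}\nabla\sqrt{p_0}\in L^2,\qquad|x|\rho_0\in L^\infty.
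\end{equation}
Then there is a unique global strong solution.
\end{theorem}

\begin{theorem}[\textbf{Boundedness of the entropy}]\label{T3}
In Theorem \ref{T2}, assume in addition that, for some $\ell>3$,
\begin{equation}\tag{H4}
\log\big(\langle x\rangle^\ell\rho_0\big)\in L^\infty,\qquad s_0\in L^\infty,
\end{equation}
where $s_0$ is the initial entropy. Then the following hold.

(i) Suppose that $\ell\le4/\gamma$, or that $\ell\le6/\gamma$ and, under $x\mapsto-x$, $(\rho_0,p_0)$ is even and $u_0$ is odd. Then $s\in L^\infty(\R^3\times(0,T))$ for every finite $T$.

(ii) If $\ell>6/\gamma$, then $s\notin L^\infty(\R^3\times(0,T))$ for some finite $T$.
\end{theorem}

\begin{remark}\label{R1}
The system is invariant under
\[
(\rho,u,p)(x,t)\mapsto(\eps^{-1}\rho,\eps u,\eps p)(x,\eps t).
\]
Let $(\rho_0,u_0,p_0)$ be any data satisfying {\rm(H1)}, $\nabla\sqrt{p_0}\in L^2$, and $\inf s_0>-\infty$. Theorem \ref{T1} applies to $(\eps\rho_0,u_0,p_0)$ for all small $\eps$. Hence the data $(\rho_0,\eps u_0,\eps p_0)$, with the original density, also produce a global solution.
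\end{remark}

\begin{remark}
Take $\rho_0=\langle x\rangle^{-\ell}$, $p_0=\eps\rho_0^\gamma$, and $u_0=\eps U$, where $\ell>3$ and $U\in C_c^\infty$ is any odd axisymmetric field. For small $\eps$ there is a unique global strong solution, of finite mass and energy. Its entropy is bounded on all finite time intervals exactly when $\ell\le6/\gamma$. For a monatomic gas the range is $3<\ell\le\frac{18}5$. These data have no isolated mass group, so there is no conflict with \cite{Xin,XY}.
\end{remark}

\begin{remark}
Without axisymmetry, we prove neither uniqueness nor boundedness of the pressure for the solution of Theorem \ref{T1}. Theorem \ref{T3} uses axisymmetry only to know that the strong solution is global. The number $\frac3{10}$ in \eqref{coef} is not optimal.
\end{remark}

We now explain the method. As $\eps\to0$ the inertia disappears, but the pressure equation does not become linear. With $2\mu+\lambda=1$, the formal limit is
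\[
u=\nabla\Delta^{-1}p,\qquad\dot p=-(1+c)p^2+c\,|\nabla^2\Delta^{-1}p|^2.
\]
This equation has no diffusion and no small parameter. Its source is the square of a singular integral, so a maximum principle is not available. Our main observation is that the Fisher information $\int|\nabla p|^2/p\,dx$ decreases along this flow, for data of any size. The heating enters through the weight $1/p$ with a favorable sign, and it absorbs both the stretching of $\nabla p$ and the gradient of the heating itself. For axisymmetric flows, the same is true with the additional weight $1/r$. That functional is critical, and it rules out singularities.

Several tools are borrowed. The estimate for $\dot u$ and the use of the effective viscous flux are due to Hoff \cite{Hoff}. The splitting of the velocity below appears in \cite{SWZ}. The logarithmic continuation argument follows \cite{BKM,HX}, and Theorem \ref{T3}(ii) uses the virial argument of \cite{Xin}. In kinetic theory, monotonicity of the Fisher information is what prevents blow-up for the Landau equation \cite{GS}; the mechanism here is different.

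Section \ref{S2} reformulates the system. Section \ref{S3} contains the inequalities for the Fisher information. Theorems \ref{T1}, \ref{T2}, and \ref{T3} are proved in Sections \ref{S4}, \ref{S5}, and \ref{S6}, respectively.

\section{Reformulation and preliminaries}\label{S2}

We use the following local result of Cho--Kim \cite{CK}; see also \cite[Section 2]{HX}.

\begin{proposition}\label{Ploc}
Under {\rm(H1)}, there is a unique strong solution on some interval $[0,T]$. The time $T$ is bounded below in terms of the coefficients, the norms in {\rm(H1)}, and $\|h\|_2$.
\end{proposition}

A strong solution has $\nabla u\in L^2(0,T;L^\infty)$. Its flow map $X(\xi,t)$ is therefore bi-Lipschitz in $\xi$, and $\rho$ and $p$ remain positive.

Dividing $\rho,p,\mu,\lambda$ by $2\mu+\lambda$, we assume from now on that $2\mu+\lambda=1$. This leaves $c$ unchanged. Put
\[
d=\dv u,\qquad S=\mathbb Du-\tfrac d3I,\qquad\beta=\gamma-1-\tfrac23c\ge0.
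\]
Then \eqref{ep} becomes
\begin{equation}\label{ep2}
\dot p=c|S|^2+\beta d^2-\gamma pd.
\end{equation}
Define
\[
\Phi=\Delta^{-1}p,\qquad w=u-\nabla\Phi,\qquad G=\dv w=d-p,\qquad f=Lu-\nabla p.
\]
Thus $G$ is the effective viscous flux. Since $L\nabla\Phi=\nabla p$, the momentum equation reads
\[
Lw=f=\rho\dot u.
\]
Elliptic estimates and the Sobolev inequalities give, for $1<q<\infty$,
\begin{equation}\label{ell}
\begin{gathered}
\|\nabla^2\Phi\|_q\le C\|p\|_q,\qquad\|\nabla^3\Phi\|_q\le C\|\nabla p\|_q,\qquad\|\nabla^2w\|_q\le C\|f\|_q,\\
\|\nabla w\|_2\le C\|f\|_{6/5},\qquad\|\nabla w\|_\infty\le C\|f\|_2^{1/2}\|f\|_6^{1/2}.
\end{gathered}
\end{equation}
The weights $1/r$ and $\min\{1/r,k\}$, $k>0$, belong to the Muckenhoupt class $A_2(\R^3)$, uniformly in $k$. For each such weight $\chi$ we therefore have \cite[Chapter V]{Stein}
\begin{equation}\label{wCZ}
\int|\nabla^3\Phi|^2\chi\le C\int|\nabla p|^2\chi,\qquad\int|\nabla^2w|^2\chi\le C\int|f|^2\chi.
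\end{equation}

We will restart solutions many times, so we need Hoff's estimate at every time, including the initial one. Set
\begin{equation}\label{Z}
Z(t)=\int\frac{|f|^2}\rho\,dx=\sup_{\varphi\in D_0^1}\Big(2\langle f,\varphi\rangle-\int\rho|\varphi|^2dx\Big).
\end{equation}

\begin{proposition}\label{PZ}
For a strong solution on $[0,T]$, the function $Z$ is absolutely continuous on $[0,T]$, and
\[
Z'+\mu\|\nabla\dot u\|_2^2\le C\big(\|\nabla u\|_4^4+\|p\|_4^4\big).
\]
\end{proposition}

\begin{proof}
Let $v=\dot u\in L^2(0,T;D_0^1)$. We have $f=\dv\mathbb T$ with $\mathbb T=2\mu\mathbb Du+(\lambda d-p)I$, and
\[
\partial_tf_i+\dv(f_iu)=\partial_j\big(\dot{\mathbb T}_{ij}+d\,\mathbb T_{ij}-\mathbb T_{ik}\partial_ku_j\big)=(Lv+\dv\mathbb F)_i,
\]
where $|\mathbb F|\le C(|\nabla u|^2+p^2)$ by \eqref{ep2}. In particular $f_t\in L^2(0,T;(D_0^1)')$. Moreover,
\[
\Big|\int\rho_t|\varphi|^2\Big|\le C\|\rho u\|_3\|\nabla\varphi\|_2^2,\qquad\rho u\in C([0,T];L^3).
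\]
Choosing $\varphi=v(\tau)$ in \eqref{Z} gives, for a.e.\ $\tau$ and every $t$,
\begin{equation}\label{Z2}
Z(t)\ge Z(\tau)+2\langle f(t)-f(\tau),v(\tau)\rangle-\int(\rho(t)-\rho(\tau))|v(\tau)|^2.
\end{equation}
Apply this also with $t$ and $\tau$ exchanged, and take difference quotients. It follows that $Z$ agrees a.e.\ with an absolutely continuous function $\tilde Z$ satisfying
\[
\tilde Z'=2\langle f_t,v\rangle-\int\rho_t|v|^2=2\langle Lv+\dv\mathbb F,v\rangle\le-\mu\|\nabla v\|_2^2+C\|\mathbb F\|_2^2.
\]
By \eqref{Z}, $Z$ is lower semicontinuous, so $Z\le\tilde Z$ everywhere.

Conversely, average \eqref{Z2} over $\tau$ in a short interval $\mathcal J$ with endpoint $t$. The last two terms contribute at most $C\int_{\mathcal J}(\|f_t\|_{(D_0^1)'}^2+\|\nabla v\|_2^2)$ in absolute value, which tends to zero with $|\mathcal J|$. Hence $Z\ge\tilde Z$ everywhere.
\end{proof}

\section{The Fisher information of the pressure}\label{S3}

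We treat two cases together. The index $j=0$ refers to general flows and $j=1$ to axisymmetric ones. Put
\[
g=\nabla p,\qquad F=\frac{|g|^2}p,\qquad I_j=\int\frac F{r^j}\,dx,\qquad D_j=\int\frac{|g|^2}{r^j}\,dx.
\]
Let $n=g/|g|$. Where $g=0$, let $n$ be any unit vector, orthogonal to $e_\theta$ if $j=1$. Define
\begin{gather*}
E_0=2\big(n\otimes n-\tfrac13I\big),\qquad E_1=E_0+e_\theta\otimes e_\theta-\tfrac13I,\\
N_j=4c\,(n\cdot\nabla)\big(\nabla^2\Phi-\tfrac p3I\big)-|g|E_j,\qquad a_0=\tfrac83+2c,\qquad a_1=3+2c.
\end{gather*}

\begin{proposition}\label{Ppt}
For a strong solution and any $\eta>0$, along almost every particle path,
\begin{equation}\label{pt}
r^j(\partial_t+u\cdot\nabla+d)\frac F{r^j}\le-(a_j-\eta)|g|^2+(1+\eta)\frac{|N_j|^2}{4c}+C_\eta|\nabla^2w|^2+C_1|G|F,
\end{equation}
where $C_1$ depends only on the coefficients.
\end{proposition}

\begin{proof}
Differentiating \eqref{ep2} gives
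\begin{equation}\label{eg}
\dot g_k=-\partial_ku\cdot g+2cS:\partial_kS+(2\beta d-\gamma p)\partial_kd-\gamma dg_k.
\end{equation}
The right-hand side belongs to $L^1(0,T;L^2\cap L^6)$. Thus $g$ is absolutely continuous along almost every path. Now use
\[
\dot F=\frac{2g\cdot\dot g}p-\frac{F\dot p}p,\qquad d=p+G,\qquad3\beta-3\gamma=-3-2c.
\]
With $\Xi=|g|S/p$, we obtain the identity
\begin{align*}
\dot F+dF={}&-\big(\tfrac83+2c\big)|g|^2-c|\Xi|^2+\Xi:\big(4c\,(n\cdot\nabla)S-|g|E_0\big)\\
&+\big(\tfrac13+2\beta-\gamma\big)GF+(4\beta-2\gamma)\,g\cdot\nabla G+\beta\Big(4\frac{Gg}p\cdot\nabla G-\frac{G^2|g|^2}{p^2}\Big).
\end{align*}
The last term is at most $4\beta|\nabla G|^2$. In the axisymmetric case,
\[
\frac{\dot r}r=\frac{u_r}r=S:e_\theta\otimes e_\theta+\frac d3.
\]
The weight $1/r$ therefore adds the terms
\[
-\tfrac13|g|^2-\tfrac13GF-\Xi:|g|\big(e_\theta\otimes e_\theta-\tfrac13I\big).
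\]
In both cases the terms containing $\Xi$ have the form $-c|\Xi|^2+\Xi:(N_j+\mathcal R)$ with $|\mathcal R|\le C|\nabla^2w|$. They are bounded by $|N_j+\mathcal R|^2/(4c)$. Young's inequality gives \eqref{pt}.
\end{proof}

The next proposition shows that the first term on the right of \eqref{pt} dominates the second after integration. It is the only place where the lower bound on $c$ is used.

\begin{proposition}\label{Pell}
Let $\frac3{10}\le c\le1$. There is $\delta>0$ such that
\[
\frac1{4c}\int\frac{|N_j|^2}{r^j}\,dx\le(a_j-2\delta)D_j
\]
for every $p\in L^1\cap L^\infty\cap H^1$ if $j=0$, and for every such $p$ that is axisymmetric with $D_1<\infty$ if $j=1$.
\end{proposition}

\begin{proof}
\emph{The case $j=0$.} The symmetric tensor $\nabla^3\Phi$ has trace $g$. It decomposes orthogonally as
\[
\partial_i\partial_k\partial_l\Phi=\tfrac15(\delta_{ik}g_l+\delta_{kl}g_i+\delta_{li}g_k)+H_{ikl},\qquad|\nabla^3\Phi|^2=\tfrac35|g|^2+|H|^2,
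\]
with $H$ symmetric and traceless. By Plancherel's theorem $\|\nabla^3\Phi\|_2=\|g\|_2$, so $\|H\|_2^2=\frac25\|g\|_2^2$.

Let $B$ be a symmetric traceless matrix. The symmetrization of $B\otimes n$ has squared norm $\frac13|B|^2+\frac23|Bn|^2$ and trace $\frac23Bn$. Since $|Bn|^2\le\frac23|B|^2$, its traceless part has squared norm
\[
\tfrac13|B|^2+\tfrac25|Bn|^2\le\tfrac35|B|^2.
\]
By duality, $|Hn|^2\le\frac35|H|^2$.

The decomposition gives
\[
N_0=\big(\tfrac85c-2\big)|g|\big(n\otimes n-\tfrac13I\big)+4c\,Hn.
\]
Hence
\[
\|N_0\|_2\le\Big[\big(2-\tfrac85c\big)\sqrt{\tfrac23}+\tfrac{4\sqrt6}5c\Big]\|g\|_2=\sqrt{\tfrac23}\,\big(2+\tfrac45c\big)\|g\|_2.
\]
The required strict inequality is $(1+\frac25c)^2<4c+3c^2$, which holds for $c\ge\frac3{10}$.

\emph{The case $j=1$.} Subscripts $r,z$ denote derivatives in this part of the proof. Put $b=\Phi_r/r$ and $\Delta'=\partial_r^2+\partial_z^2$, so that $p=\Delta'\Phi+b$. In the cylindrical frame, $\nabla^2\Phi$ is block diagonal. Its blocks are the Hessian of $\Phi$ in $(r,z)$ and the entry $b$.

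Let $n^\perp$ be a meridional unit vector orthogonal to $n$. Then $E_1=n\otimes n-n^\perp\otimes n^\perp$. If $N'$ is the traceless part of the meridional block of $N_1$, then
\[
|N_1|^2=|N'|^2+\tfrac32(N_1)_{\theta\theta}^2,\qquad(N_1)_{\theta\theta}=\tfrac{4c}3\,n\cdot(3\nabla b-g).
\]
Write $\bar\partial=\partial_r+i\partial_z$ and identify $n$ with $e^{i\vartheta}$. A direct computation gives
\[
N'_{rr}+iN'_{rz}=e^{i\vartheta}\,\bar\partial\big((c-1)p-cb\big)+c\,e^{-i\vartheta}\,\bar\partial^3\Phi.
\]
Since $|N'|^2=2|N'_{rr}+iN'_{rz}|^2$, it follows that
\begin{equation}\label{N1}
\frac{|N_1|^2}{4c}\le\frac1{2c}\Big((1-c)|g|+c|\nabla b|+c|\bar\partial^3\Phi|\Big)^2+\frac{2c}3|3\nabla b-g|^2.
\end{equation}

We estimate the integral of the right-hand side against $dx/r=2\pi\,dr\,dz$. By \eqref{wCZ}, this integral depends continuously on $g\in L^2(dx/r)$. After cutting off and mollifying radially, we may assume $p\in C_c^\infty$. The cut-off error tends to zero because
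\[
R^{-2}\int_{|x|<2R}\frac{p^2}r\,dx\le CR^{-1}\|p\|_\infty^2+R^{-2}\|p\|_2^2.
\]
Then $\Phi$ and $b$ extend to smooth functions on the $(r,z)$-plane, even in $r$. They decay sufficiently fast for the integrations by parts below.

Let $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\{r>0\},dr\,dz)$, and put
\[
\alpha=\|\nabla\Delta'\Phi\|,\qquad\tau=\|\nabla b\|.
\]
Plancherel's theorem in the plane gives $\|\bar\partial^3\Phi\|=\alpha$ and $\|\Phi_{zzz}\|\le\alpha$. From $\Phi_r=rb$ we have
\[
\Phi_{rrr}=2b_r+rb_{rr},\qquad\Phi_{rzz}=rb_{zz},\qquad\Phi_{rrz}=b_z+rb_{rz}.
\]
Integration by parts yields
\[
(\Phi_{rrr},b_r)=\tfrac32\|b_r\|^2,\qquad(\Phi_{rzz},b_r)=(\Phi_{rrz},b_z)=\tfrac12\|b_z\|^2.
\]
Therefore $(\nabla\Delta'\Phi,\nabla b)\ge\tau^2-\alpha\tau$. Since $g=\nabla\Delta'\Phi+\nabla b$, we get
\[
\|g\|^2\ge\alpha^2-2\alpha\tau+3\tau^2=(\alpha-\tau)^2+2\tau^2.
\]
This has two consequences. By the Cauchy--Schwarz inequality, $\alpha+\tau\le\sqrt3\,\|g\|$. Also,
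\[
\|3\nabla b-g\|^2=6\tau^2+3\alpha^2-2\|g\|^2\le4\|g\|^2,
\]
because $6(\alpha^2-2\alpha\tau+3\tau^2)-6\tau^2-3\alpha^2=3(\alpha-2\tau)^2\ge0$.

Inserting these bounds in \eqref{N1} gives
\[
\frac{\|N_1\|^2}{4c}\le\Big[\frac{(1-c+\sqrt3\,c)^2}{2c}+\frac{8c}3\Big]\|g\|^2.
\]
The bracket is convex in $c$. At $c=\frac3{10}$ it is less than $3.3$, while $a_1=3.6$. At $c=1$ it equals $\frac{25}6$, while $a_1=5$. Hence it is strictly less than $a_1$ on the whole interval.
\end{proof}

\begin{proposition}\label{PF}
Consider a strong solution on $[0,T]$ with $I_0(0)<\infty$, and put $\Gamma(t)=\int_0^t\|G\|_\infty d\tau$. For $j=0$ and $t\le T$,
\begin{equation}\label{Fisher}
e^{-C_1\Gamma(t)}I_j(t)+\delta\int_0^te^{-C_1\Gamma}D_j\,d\tau\le I_j(0)+C\int_0^t\!\!\int\frac{|\nabla^2w|^2}{r^j}\,dx\,d\tau.
\end{equation}
The same holds for $j=1$ if the solution is axisymmetric, $I_1(0)<\infty$, and $\int_0^T\!\int|f|^2/r<\infty$. The constants depend only on the coefficients.
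\end{proposition}

\begin{proof}
Let $J=\det\nabla_\xi X$, so that $J_t=dJ$. Multiply \eqref{pt} by $e^{-C_1\Gamma}Jr^{-j}$, and integrate in time and in $\xi$. For small $\eta$, Proposition \ref{Pell} gives \eqref{Fisher}, provided $D_j\in L^1(0,T)$. This condition is clear for $j=0$.

For $j=1$, take $\chi=\min\{1/r,k\}$, which satisfies $|\dot\chi|\le\|\nabla u\|_\infty\chi$. Use \eqref{pt} with $j=0$, together with \eqref{wCZ} and $|g|^2\le\|p\|_\infty F$. This gives
\[
\int F\chi\,\Big|_0^t\le C\int_0^t\Big[\big(\|\nabla u\|_\infty+\|p\|_\infty\big)\int F\chi+\int\frac{|f|^2}r\Big]d\tau.
\]
Gronwall's inequality and the limit $k\to\infty$ show that $I_1$ is bounded on $[0,T]$. Hence so is $D_1$.
\end{proof}

\section{Global existence in the presence of far field vacuum}\label{S4}

The approximate solutions will be exact solutions whose pressure is occasionally cut off. Fix $K\ge\max\{1,\|p_0\|_\infty\}$, and follow the strong solution until the first time at which $\|p\|_\infty=2K$. At that time, keep $\rho$ and make the replacement
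\begin{equation}\label{jump}
p^+=\min\{p^-,K\},\qquad u^+=u^-+\nabla\Delta^{-1}(p^+-p^-).
\end{equation}
This leaves $w$, $G$, $f$, and $Z$ unchanged, and it does not increase $p$, $|\nabla p|$, or $F$. By Proposition \ref{PZ}, the new state satisfies (H1). Restart by Proposition \ref{Ploc}, and repeat.

We call the result the \emph{$K$-solution}. For $K=\infty$ it is the strong solution itself. Inequality \eqref{Fisher} with $j=0$ and Proposition \ref{PZ} remain valid across the jumps. Put
\[
\mathcal D=\|\nabla p\|_2^2+\|\nabla^2w\|_2^2.
\]

\begin{proposition}\label{Pap}
Assume {\rm(H1)} and {\rm(H2)} with $\eps_0$ sufficiently small. Let the $K$-solution, $K\le\infty$, be defined on $[0,T]$ with finitely many jumps. Then \eqref{rhob} holds, $\Gamma(T)\le1$, and
\begin{gather*}
\sup_{[0,T]}\big(\|p\|_1+\|p\|_3+I_0+\|\nabla u\|_2+\eps Z\big)\le C,\\
\int_0^T\big(\mathcal D+\|\nabla u\|_4^4+\|p\|_4^4+\eps\|\nabla\dot u\|_2^2\big)dt\le C.
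\end{gather*}
The constants $\eps_0$ and $C$ depend only on $M,\mu,\lambda,\gamma$.
\end{proposition}

\begin{proof}
Assume that
\begin{equation}\label{boot}
\Gamma(T)\le1,\qquad\int_0^T\|\nabla^2w\|_2^2dt\le1,\qquad\sup_{[0,T]}\|p\|_1\le2M,\qquad\sup_{[0,T]}\eps^2Z\le1.
\end{equation}
These inequalities are strict at $T=0$. The quantities in them are continuous in time, except that $\|p\|_1$ may jump downward. It therefore suffices to derive the stated bounds from \eqref{boot} and to improve \eqref{boot} strictly.

\emph{Step 1: the density.} Since $\dot\rho=-\rho(p+G)$, we have
\begin{equation}\label{rhoX}
\rho(X(\xi,t),t)\le e\rho_0(\xi).
\end{equation}
With conservation of mass, this gives $\|\rho\|_{3/2}\le e\eps$ and $\|\rho\|_\infty\le e\eps\le1$.

The inequality $\rho^\gamma\le Mp$ is preserved between jumps by \eqref{es}. It is preserved at jumps because $\rho\le1\le K$. Thus $\tilde\rho=e^{-\Gamma}\rho$ satisfies $\dot{\tilde\rho}\le-\tilde\rho^{1+\gamma}/M$, and \eqref{rhob} follows. By \eqref{ell} and the H\"older and Sobolev inequalities,
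\begin{equation}\label{slave}
Z\le C\eps\|\nabla\dot u\|_2^2,\qquad\|\nabla w\|_{H^1}^2\le C\eps Z.
\end{equation}

\emph{Step 2: the pressure.} By \eqref{Fisher} and \eqref{boot},
\[
\sup_{[0,T]}I_0+\int_0^T\mathcal D\,dt\le C,\qquad\|p\|_3=\|\sqrt p\|_6^2\le CI_0\le C.
\]
Between jumps, \eqref{ep2} gives
\begin{equation}\label{p3}
\frac d{dt}\|p\|_3^3\le C\int p^2\big(|\nabla u|^2+p^2\big)\le C\|p\|_3^2\,\mathcal D.
\end{equation}
Interpolation gives $\|p\|_3^{5/2}\le\|p\|_1^{1/2}\|p\|_6^2\le C\mathcal D$. Together these yield
\[
\frac d{dt}\|p\|_3^{5/2}+\|p\|_3^{5/2}\le C\mathcal D.
\]
Define
\[
Y(t)=e^{-t}+\int_0^te^{\tau-t}\mathcal D(\tau)\,d\tau.
\]
Then
\begin{equation}\label{Y}
\|p\|_3\le CY^{2/5},\qquad Y'\ge-Y,\qquad\sup_{[0,T]}Y+\int_0^TY\,dt\le C.
\end{equation}
In particular,
\[
\|p\|_2\le\|p\|_1^{1/4}\|p\|_3^{3/4}\le CY^{3/10},\qquad\|p\|_4^4\le\|p\|_3^2\|p\|_6^2\le CY^{4/5}\mathcal D.
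\]

\emph{Step 3: the acceleration.} Let $m=Y^{-4/5}$. Then $m(0)=1$, $m\ge1/C$, and $m'\le m$. By \eqref{boot} and \eqref{slave},
\[
\|\nabla w\|_4^4\le C\eps^2Z^2\le C\eps\|\nabla\dot u\|_2^2.
\]
Proposition \ref{PZ}, \eqref{slave}, and Step 2 now give
\[
(mZ)'+\mu m\|\nabla\dot u\|_2^2\le C\mathcal D+C\eps m\|\nabla\dot u\|_2^2.
\]
For small $\eps$ the last term is absorbed. Since $Z(0)\le M/\eps$, we obtain
\begin{equation}\label{mZ}
\sup_{[0,T]}mZ+\int_0^Tm\|\nabla\dot u\|_2^2dt\le\frac C\eps.
\end{equation}
All the stated bounds follow.

\emph{Step 4: improvement of \eqref{boot}.} From \eqref{slave} and \eqref{mZ},
\[
\sup_{[0,T]}\eps^2Z+\int_0^T\|\nabla^2w\|_2^2dt\le C\eps.
\]
Next, \eqref{ell} implies
\[
\|G\|_\infty\le C\|\rho\|_3^{1/2}\|\rho\|_\infty^{1/2}\|\nabla\dot u\|_2\le C\eps^{1/4}\|\rho\|_\infty^{3/4}\|\nabla\dot u\|_2.
\]
By H\"older's inequality, \eqref{rhob}, \eqref{Y}, and \eqref{mZ},
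\begin{align*}
\Gamma(T)&\le C\eps^{\frac14}\Big(\int_0^T\|\rho\|_\infty^{15/2}\Big)^{\frac1{10}}\Big(\int_0^TY\Big)^{\frac25}\Big(\int_0^Tm\|\nabla\dot u\|_2^2\Big)^{\frac12}\\
&\le C\eps^{\frac12-\frac\gamma{10}}\le C\eps^{\frac13}.
\end{align*}
Finally, between jumps,
\begin{align*}
\frac d{dt}\int p&=(\gamma-1)\int(Q-pd)=-(\gamma-1)\int\rho\dot u\cdot u\\
&\le C\eps\|\nabla\dot u\|_2\big(Y^{3/10}+\eps\|\nabla\dot u\|_2\big).
\end{align*}
By \eqref{mZ} and $\int_0^TY^{7/5}\le C$, the time integral of the last expression is at most $C\eps^{1/2}$. Hence $\|p\|_1\le M+C\eps^{1/2}$. For small $\eps_0$, all four inequalities in \eqref{boot} are strict.
\end{proof}

\begin{proposition}\label{Pcont}
Under the assumptions on the data in Proposition \ref{Pap}, let the $K$-solution, $K\le\infty$, be defined on $[0,T_*)$ with $T_*<\infty$. Suppose that
\begin{equation}\label{log}
\|\nabla^2\Phi\|_\infty\le\phi(t)\log\Lambda,\qquad\Lambda:=e+\|\nabla p\|_6,\qquad\phi\in L^2(0,T_*).
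\end{equation}
Then there are only finitely many jumps in $[0,T_*)$, and the $K$-solution extends beyond $T_*$.
\end{proposition}

\begin{proof}
For $q=2,6$, we have $\|f\|_q\le C\|\nabla\dot u\|_2$, and the right-hand side belongs to $L^2(0,T_*)$. By \eqref{ell} and \eqref{log},
\[
\|\nabla u\|_\infty+\|p\|_\infty\le C\big(\phi+\|\nabla\dot u\|_2\big)\log\Lambda.
\]
Equation \eqref{eg} gives, between jumps,
\[
\frac d{dt}\|\nabla p\|_q\le C\big(\|\nabla u\|_\infty+\|p\|_\infty\big)\big(\|\nabla p\|_q+\|\nabla\dot u\|_2\big),\qquad q=2,6.
\]
Consequently,
\[
(\log\Lambda)'\le C\big(1+\phi^2+\|\nabla\dot u\|_2^2\big)\log\Lambda.
\]
Jumps do not increase $\Lambda$, so $\Lambda$ is bounded. It follows that $\nabla u$ and $p$ belong to $L^2(0,T_*;L^\infty)$. Then $\|\nabla p\|_2$ is bounded as well. So are $\|\nabla\rho\|_2$ and $\|\nabla\rho\|_6$, because
\[
\frac d{dt}\|\nabla\rho\|_q\le C\|\nabla u\|_\infty\|\nabla\rho\|_q+C\|\nabla^2u\|_q.
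\]

Between two consecutive jumps, $\|p\|_\infty$ rises from $K$ to $2K$. Since $\dot p\in L^1(0,T_*;L^\infty)$, this happens only finitely often. Finally, $Z$ is bounded, and so is $\|\nabla u\|_{H^1}$, by \eqref{ell} and \eqref{slave}. Proposition \ref{Ploc}, applied at times close to $T_*$, extends the solution.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
For finite $K$, condition \eqref{log} follows from $p\le2K$ and the classical estimate
\[
\|\nabla^2\Phi\|_\infty\le C\big(1+\|p\|_1+\|p\|_\infty\log\Lambda\big).
\]
Thus the $K$-solution $(\rho_K,u_K,p_K)$ is global, and it obeys Proposition \ref{Pap} uniformly in $K$.

We first show that the jumps vanish as $K\to\infty$. Denote them by $[p]_i$ and $[u]_i$. The $i$-th jump lowers $\int p_K^3$ by at least $K^2\|[p]_i\|_1$. By \eqref{p3}, the total increase of $\int p_K^3$ between jumps is bounded. With \eqref{jump}, this gives
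\begin{equation}\label{jumps}
\sum_i\|[p]_i\|_1\le CK^{-2},\qquad\sum_i\|[u]_i\|_{L^1(B_R)}\le CRK^{-2}.
\end{equation}

Fix $R$ and $T$. Between jumps, the time derivatives $\dot p_K-u_K\cdot\nabla p_K$ and $\dot u_K-u_K\cdot\nabla u_K$ are bounded in $L^2(0,T;L^1(B_R))$. Hence $(p_K,u_K)$ has uniformly bounded variation in time, with values in $L^1(B_R)$. Moreover:
\begin{itemize}
\item $p_K$ is bounded in $L^2(0,T;H^1(B_R))\cap L^\infty(0,T;L^3)$;
\item $u_K$ is bounded in $L^2(0,T;H^2(B_R))\cap L^\infty(0,T;H^1(B_R))$.
\end{itemize}
Simon's compactness theorem \cite{Simon} and interpolation give a subsequence such that, for all $R$ and $T$,
\[
p_K\to p\mbox{ in }L^2(B_R\times(0,T)),\qquad u_K\to u\mbox{ in }L^2(0,T;H^1(B_R)),
\]
and $\rho_K\to\rho$ weak-* in $L^\infty$.

The $K$-solution satisfies \eqref{erho} and, up to jump terms controlled by \eqref{jumps}, the equations
\begin{gather*}
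(\rho u)_t+\dv(\rho u\otimes u)=Lu-\nabla p,\\
p_t+\dv(pu)=(\gamma-1)(Q-pd).
\end{gather*}
The convergences above suffice to pass to the limit in these equations, including $Q$ and the initial conditions. They also identify the weak limits of $\dot u_K$ and $\dot p_K$ with $\dot u$ and $\dot p$.

The stated regularities follow by lower semicontinuity, using \eqref{Z} for $\sqrt\rho\,\dot u$. The bounds \eqref{rhob} pass to the limit by convexity. Testing \eqref{erho} with products of $u$ and cut-off functions gives $\rho\dot u=Lu-\nabla p$ a.e.

In the same way,
\[
\frac d{dt}\int\frac12\rho|u|^2=\int\rho\dot u\cdot u=-\frac1{\gamma-1}\frac d{dt}\int p.
\]
Here the cut-offs can be removed because $pu$ and $\rho|u|^3$ are integrable in space. This proves conservation of energy.

Finally, if the strong solution exists on $[0,T]$, then no jump occurs there for large $K$. So it coincides with the limit on $[0,T]$.
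\end{proof}

\section{Global well-posedness for axisymmetric data}\label{S5}

From now on $K=\infty$, and constants may depend on the data and on $\eps$. By Proposition \ref{Pap},
\[
\|u\|_\infty\le C\|\nabla u\|_2^{1/2}\|\nabla^2u\|_2^{1/2}\le C\mathcal D^{1/4}.
\]
Since $\mathcal D$ is integrable in time,
\begin{equation}\label{disp}
|X(\xi,t)-\xi|\le Ct^{3/4},
\end{equation}
with $C$ independent of $t$.

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
By uniqueness, the local strong solution is axisymmetric. Suppose that its maximal existence time $T_*$ is finite. We will verify \eqref{log}.

By (H3), \eqref{rhoX}, and \eqref{disp}, we have $\rho\le C\langle x\rangle^{-1}$ on $[0,T_*)$. Since $\langle x\rangle^{-2}r^{-1}\in L^{3/2}$,
\[
\int\frac{|f|^2}r\,dx\le\Big\|\frac{\rho^2}r\Big\|_{3/2}\|\dot u\|_6^2\le C\|\nabla\dot u\|_2^2\in L^1(0,T_*).
\]
Proposition \ref{PF} with $j=1$, \eqref{wCZ}, and $\Gamma\le1$ now give
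\begin{equation}\label{D1}
\int_0^{T_*}D_1\,dt<\infty.
\end{equation}

A circle meets a ball of radius $R$ in an arc of length at most $2\pi R$. As $|g|$ is independent of $\theta$, it follows that, for every $x$ and $R$,
\[
\int_{B_R(x)}|g|^2dx\le2\pi R\iint|g|^2dr\,dz=RD_1.
\]
Write $\nabla^2\Phi=\nabla\Delta^{-1}g$ and decompose the kernel dyadically. Then
\begin{align*}
|\nabla^2\Phi(x)|&\le C\sum_{R\in2^{\mathbb Z}}R^{-2}\int_{B_R(x)}|g|\\
&\le C\sum_{R\in2^{\mathbb Z}}\min\big\{R^{1/2}\|g\|_6,\ D_1^{1/2},\ R^{-1/2}\|g\|_2\big\}.
\end{align*}
Use the three bounds for $R<\Lambda^{-2}$, for $\Lambda^{-2}\le R\le1$, and for $R>1$, respectively. This gives
\[
\|\nabla^2\Phi\|_\infty\le C\big(1+D_0^{1/2}+D_1^{1/2}\big)\log\Lambda.
\]
By Proposition \ref{Pap} and \eqref{D1}, this is \eqref{log}. Proposition \ref{Pcont} then extends the solution beyond $T_*$, a contradiction. Uniqueness is part of Proposition \ref{Ploc}.
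\end{proof}

\section{Boundedness of the entropy}\label{S6}

Assume (H4), and put $\sigma=\gamma\ell/2$. On any finite interval $[0,T]$ we have $\nabla u\in L^2(0,T;L^\infty)$. Together with \eqref{disp}, this gives
\begin{equation}\label{comp}
C_T^{-1}\langle x\rangle^{-\ell}\le\rho(x,t)\le C_T\langle x\rangle^{-\ell}.
\end{equation}
The entropy is bounded below by \eqref{es}. It is bounded above if and only if $\langle x\rangle^{2\sigma}p$ is bounded.

\begin{proposition}\label{Pdec}
Assume the hypotheses of Theorem \ref{T3}(i). For $R\ge1$, let
\[
\omega=\min\{\langle x\rangle,R\},\qquad P(t)=\|\omega^{2\sigma}p(t)\|_\infty.
\]
Then, for a.e.\ $t\in(0,T)$ and with $C_T$ independent of $R$,
\[
\|\omega^\sigma\nabla u\|_\infty\le C_T\big(1+P^{1/2}+\|\nabla\dot u\|_2+\|\nabla u\|_\infty\big).
\]
\end{proposition}

\begin{proof}
It suffices to consider $|x|\ge4$. Note that $\sigma\le3$. Since $\gamma\le\frac53$ and $\ell>3$, we also have
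\begin{equation}\label{gap}
\ell-\max\{\sigma,2\}>\tfrac12.
\end{equation}

We begin with $\nabla^2\Phi$. It is the sum of $\frac p3I$ and a singular integral of $p$, whose kernel is $O(|x-y|^{-3})$ and has mean zero on spheres. Let $P_x$ be the supremum of $p$ over $B_{|x|/2}(x)$, so that $P_x\le CP\omega(x)^{-2\sigma}$. The pressure is bounded in $W^{1,6}\subset C^{1/2}$ on $[0,T]$. Hence $p(x)\le C_TP_x^{1/2}$, and
\[
|p(y)-p(x)|\le C_TP_x^{1/2}|x-y|^{1/4}\qquad\mbox{for }|x-y|\le1.
\]
Thus the region $|x-y|\le1$ contributes at most $C_TP_x^{1/2}$. The region $1<|x-y|<|x|/2$ contributes at most
\[
CP_x^{1/2}\int_{|x-y|>1}\frac{p(y)^{1/2}}{|x-y|^3}\,dy\le CP_x^{1/2}\|p\|_1^{1/2}.
\]
The remaining region contributes at most $C|x|^{-3}\|p\|_1$. Therefore $\omega^\sigma|\nabla^2\Phi|\le C_T(1+P^{1/2})$.

Next, $\nabla w=\mathcal K*f$, where $\mathcal K$ is smooth off the origin and homogeneous of degree $-2$. By \eqref{comp}, \eqref{gap}, and H\"older's inequality with $\dot u\in L^6$,
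\begin{gather*}
\int_{|x-y|<|x|/2}\frac{|f(y)|}{|x-y|^2}\,dy\le C_T|x|^{\frac12-\ell}\|\nabla\dot u\|_2\le C_T|x|^{-\sigma}\|\nabla\dot u\|_2,\\
\int\langle y\rangle^{\max\{\sigma,2\}-2}|f(y)|\,dy\le C_T\|\nabla\dot u\|_2.
\end{gather*}
If $\sigma\le2$, these two estimates give $|\nabla w(x)|\le C_T|x|^{-\sigma}\|\nabla\dot u\|_2$.

If $2<\sigma\le3$, the data are symmetric under $x\mapsto-x$. By uniqueness $f$ is odd, so $\int f=0$. We may then replace $\mathcal K(x-y)$ by $\mathcal K(x-y)-\mathcal K(x)$. For $|x-y|\ge|x|/2$,
\[
|\mathcal K(x-y)-\mathcal K(x)|\le C|x|^{-2}\min\{1,|y|/|x|\}\le C|x|^{-\sigma}|y|^{\sigma-2}.
\]
For $|x-y|<|x|/2$, we have $|\mathcal K(x)|\le C|x|^{-\sigma}|y|^{\sigma-2}$. The same bound for $\nabla w$ follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
(i) Multiply \eqref{ep} by $\omega^{2\sigma}$ and integrate along particle paths. Since $|\dot\omega|\le\|u\|_\infty\,\omega$, Proposition \ref{Pdec} gives
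\[
P(t)\le P(0)+C_T\int_0^t\Big[\big(1+\|u\|_\infty+\|\nabla u\|_\infty\big)P+1+\|\nabla\dot u\|_2^2+\|\nabla u\|_\infty^2\Big]d\tau.
\]
By (H4), $P(0)$ is bounded independently of $R$. Gronwall's inequality and the limit $R\to\infty$ show that $\langle x\rangle^{2\sigma}p$ is bounded on $[0,T]$. Hence $s$ is bounded there.

(ii) Suppose that $\gamma\ell>6$ and that $s$ is bounded on every finite time interval. Since $c|S|^2\le(\gamma-1)Q$, \eqref{es} and \eqref{comp} give
\[
\int_0^T|S(X(\xi,t),t)|^2dt\le C_T\langle\xi\rangle^{-\gamma\ell}.
\]
Consequently, as $R\to\infty$,
\begin{equation}\label{tail}
\int_0^T\!\!\int_{|x|>R}|S|^2dx\,dt=O(R^{3-\gamma\ell})=o(R^{-3}).
\end{equation}

Choose $\psi\in C_c^\infty(B_2)$ equal to $|x|^2/2$ on $B_1$, and put $\psi_R=R^2\psi(\cdot/R)$. Integration by parts gives $\int S:\nabla^2\psi_R=\frac23\int d\,\Delta\psi_R$. Hence
\[
\int f\cdot\nabla\psi_R=\int(p-d)\Delta\psi_R=\int p\,\Delta\psi_R-\frac32\int S:\nabla^2\psi_R.
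\]
The last integrand vanishes on $B_R$, because $S$ is traceless. By \eqref{tail}, its space-time integral tends to zero.

Since $\ell>6/\gamma\ge\frac{18}5>\frac72$, we have $|x|\rho\in L^{6/5}$, and so $|x|f\in L^1(\R^3\times(0,T))$. Letting $R\to\infty$ yields
\[
\int_0^T\!\!\int\rho\dot u\cdot x=3\int_0^T\!\!\int p.
\]
Let $V(t)=\int\rho u\cdot x\,dx$, and let $\mathcal E_0>0$ be the conserved energy. As $3(\gamma-1)\le2$, we obtain
\[
V(T)-V(0)=\int_0^T\!\!\int\big(\rho|u|^2+3p\big)\ge3(\gamma-1)\mathcal E_0T.
\]
On the other hand, \eqref{rhoX}, conservation of mass, and \eqref{disp} give
\[
|V(T)|\le\|u\|_6\|x\rho\|_{6/5}\le C\|X(\cdot,T)\rho_0\|_{6/5}\le C(1+T^{3/4}),
\]
with $C$ independent of $T$. The last two inequalities are incompatible for large $T$.
\end{proof}

\end{document}
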